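\documentclass[12pt]{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{secdot}
\usepackage{sectsty}
\sectionfont{\center \normalsize}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ques}[thm]{Question}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\cores}{cor}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Lie}{Lie}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{\large\textbf{SERRE'S QUESTION AND THE DEGREES OF CLOSED POINTS ON TORSORS}}
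\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Serre asked whether a torsor under a connected linear algebraic group is trivial as soon as it has a zero-cycle of degree 1. We show that not even a bounded version of this holds. There is a single torsor $X$ under a semisimple group such that, for every $N$, over a suitable field extension $X$ has a zero-cycle of degree 1 while all of its closed points of degree at most $N$ have even degree. We also show that Totaro's question has no bounded version for a fixed torus or a fixed split simple group.
\end{abstract}

\section{Introduction}

The index of a variety is the greatest common divisor of the degrees of its closed points. For torsors under connected groups, it has long been hoped that the index controls the closed points themselves.

\medskip\noindent
\textbf{Serre's Question} (\cite[\S 2.4]{serre}). Is a torsor of index 1 under a connected linear algebraic group trivial?

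\medskip\noindent
\textbf{Totaro's Question} (\cite{totaro}). Does a torsor of index $d$ under such a group have a closed \'etale point of degree $d$?

\medskip
Serre's question has a positive answer for orthogonal groups by Springer's theorem, for unitary groups by Bayer--Lenstra \cite{BL}, and over number fields by Sansuc \cite{sansuc}. Bhaskhar \cite{bhaskhar} deduced a positive answer for reductive groups of types $A$, $B$ and $C$ from the norm principle of Barquero--Merkurjev \cite{BM}. Scavia \cite{scavia} recently extended this to factors of type $D$ coming from quadratic forms. Ofek--Reichstein--Scavia \cite{ORS} answered both questions positively for complex groups over iterated Laurent series fields over $\C$. On the other hand, Gordon-Sarney and Suresh \cite{GS} found torsors of index 2 with no closed point of degree 2, and asked whether this can happen for absolutely simple groups.

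A counterexample to either question leaves room for a weaker statement. The model is Coray's theorem that a cubic surface of index 1 has a closed point of degree 1, 4 or 10. Colliot-Th\'el\`ene \cite{CTdP} proved bounds of this kind for all geometrically rational surfaces, although such a surface of index 1 need not have a rational point, and he asked about rationally connected varieties of higher dimension. Voisin \cite{voisin} showed that boundedness fails for some Fano manifolds. For torsors, the question reads as follows.

\medskip\noindent
\textbf{The Bounded Question}. Given a connected linear algebraic group $G$, is there an integer $N(G)$ such that the index of every $G$-torsor, over every field extension, is the greatest common divisor of the degrees of its closed points of degree at most $N(G)$?

\medskip
Our main result, proved in Section 5 (see \ref{main}), is that the answer is negative already for index 1.

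\begin{thm}\label{A}
There exist a field $K$ finitely generated over $\C$, a connected semisimple group $G$ over $K$, and a $G$-torsor $X$ with the following property. For every $N$, there is a finitely generated extension of $K$ over which $X$ has a zero-cycle of degree 1 but no closed point of odd degree at most $N$.
\end{thm}

Thus Serre's question has a negative answer, and it cannot be repaired by any bound depending on the group, or even on the torsor. The proof has two inputs. In Section 3, we prove the following (see \ref{nine}, \ref{split}), which also answers the question of \cite{GS}.

\begin{thm}\label{B}
Let $G$ be $PGL_2^9$, or the split group $SO_r$ or $Spin_r$ with $r\geq 360$. For every odd $n$, there is a $G$-torsor of index 16 over an extension of $\C$ for which $16n$ is the least degree of a closed point that is not divisible by 32. The same holds for a fixed torus of rank 9.
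\end{thm}

In Section 4, we give a group of type $D_4$ for which the norm principle fails (see \ref{D4}). This failure is what allows us to pass from index 16 to index 1.

Several ideas come from earlier work. The unramified Brauer class in Section 3 is the one behind Saltman's counterexample to Noether's problem \cite{saltman}. Bounding degrees by the rank of an invariant on a generic symmetric power goes back to Mumford, and is used in \cite{voisin}. The unramified classes in Section 5 are modelled on Brauer classes of multinorm tori \cite{CTtori}.

The fields in our examples have transcendence degree growing with $N$, so the following is left open.

\begin{ques}
Does the bounded question have a positive answer for torsors over one fixed finitely generated field?
\end{ques}

\section{Laurent Series Fields}

In this section, we fix notation and recall some standard facts. All fields contain $\C$. We identify $\mu_n$ with $\Z/n$ and write $(x)$ for the class of $x$ in $H^1$. We write $x\equiv y$ if $x/y$ is a square. A \emph{Laurent field} over $M$ is a field $\cM=M((\pi_1))\cdots((\pi_r))$.

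\medskip\noindent
(L1) The cohomology $H^*(\cM,\Z/n)$ is a free $H^*(M,\Z/n)$-module on the products of distinct classes $(\pi_i)$, so we may speak of the \emph{coefficients} of a class. A finite extension $\cM'/\cM$ is a Laurent field over its residue field $M'$. It has degree $e[M':M]$, where $e$ is the ramification index, and $\cores_{\cM'/\cM}=e\cores_{M'/M}$ on classes coming from $M'$. If $e$ is odd, we may and do choose the variables of $\cM'$ so that $\pi_i'\equiv\pi_i$.

\medskip\noindent
(L2) Let $V$ be a smooth geometrically integral variety over $F$, and let $P\in V(M)$ for an extension $M/F$. Completing $V_M$ at $P$ embeds $F(V)$ in a Laurent field $\cM$ over $M$. Over $\cM$, a finite \'etale algebra defined near $P$ becomes isomorphic to its fibre at $P$. A unit of such an algebra becomes its value at $P$ times an $n$th power, for any $n$.

\medskip\noindent
(L3) A cohomology class $\theta$ of $F(V)$ which is unramified over $F$ has a value $\theta(P)$ at every point $P\in V(M)$, and $\theta=\theta(P)$ over the field $\cM$ of (L2). Unramified classes pull back to unramified classes under morphisms of smooth varieties, and they are constant on open subsets of affine spaces (cf. \cite{CTbir}). In particular, points joined by a chain of rational curves give the same value.

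\medskip\noindent
(L4) A torsor under a reductive group over $M$ which becomes trivial over a Laurent field over $M$ is trivial \cite{florence}. By (L1), if it has no closed point of odd degree, then it has none over any Laurent field over $M$, and hence none over any purely transcendental extension of $M$.

\section{Examples of Index 16}

In this section, we construct nine quaternion algebras whose common splitting fields give Theorem \ref{B}. For a tuple $x=(x_1,\dots,x_4)$ of nonzero elements of a field, consider the five quaternion algebras
\begin{equation}\label{five}
(x_1,x_3),\quad (x_1,x_4),\quad (x_2,x_3),\quad (x_2,x_4),\quad (x_1x_3,x_2x_4).
\end{equation}

\begin{lem}\label{unram}
If the algebras (\ref{five}) are split, then $(x_1,x_2)=(x_3,x_4)$, and this class is unramified at every discrete valuation trivial on $\C$.
\end{lem}

\begin{proof}
Expanding the fifth symbol gives the equality. If $x_3$ and $x_4$ have even valuation, then $(x_3,x_4)$ is unramified. Suppose $x_j$ has odd valuation for some $j\in\{3,4\}$. Over the completion, $(x_1,x_j)=(x_2,x_j)=0$ forces each of $x_1,x_2$ to be $1$ or $x_j$ modulo squares. Hence $(x_1,x_2)$ is split over the completion.
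\end{proof}

Let $k$ be a field and let $a=(a_1,\dots,a_4)$, $b=(b_1,\dots,b_4)$ be variables. Over an extension of $k(a,b)$, call $x$ a \emph{solution} if the five algebras (\ref{five}) and the four algebras $(a_i,b_ix_i)$ are all split.

\begin{prop}\label{residue}
For every odd $n$, there is a finitely generated extension $k_n/k(a,b)$ such that
\begin{enumerate}
\item $k(a,b)$ is algebraically closed in $k_n$, and the classes $(a_1)(a_2)(b_1)(b_2)$ and $(a_3)(a_4)(b_3)(b_4)$ are nonzero in $H^4(k_n,\Z/2)$;
\item there is a solution over an extension of $k_n$ of degree $n$;
\item there is no solution over an extension of $k_n$ of odd degree less than $n$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $Z\to\G_m^4$ be the fibre product of the five conic bundles given by (\ref{five}). It is smooth and unirational. By (\ref{unram}), the class $\gamma=(x_1,x_2)$ on $Z$ is unramified.

We claim that $\sum_{i=1}^n \mathrm{pr}_i^*\gamma$ has index at least $2^n$ over $\bar k(Z^n)$. By the index reduction formula \cite{SvdB}, its index is the least index, over the rational function field in $4n$ variables, of a class obtained by adding to it some of the $5n$ symbols (\ref{five}). Such a class corresponds to an orthogonal sum of $n$ alternating forms on $\mathbb F_2^4$. Each of these is nonzero, because $e_1\wedge e_2$ is not in the span of the five bivectors given by (\ref{five}). So the class is a tensor product of at least $n$ quaternion algebras whose slots are monomials independent modulo squares. Such a product is a division algebra, and the claim follows. In particular, $\gamma\neq0$ over $\bar k(Z)$.

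Let $Y$ be the variety of tuples consisting of $(a,b)\in\G_m^8$, points $z_1,\dots,z_n\in Z$, and solutions of the equations
$$u_{ij}^2-a_iv_{ij}^2=b_i\,x_i(z_j)\qquad(1\le i\le 4,\ 1\le j\le n).$$
It is smooth over $\G_m^8$ with geometrically integral fibres. Put $k_n=k(Y)^{S_n}$. Then $k(a,b)$ is algebraically closed in $k_n$, and there is a solution over $k(Y)^{S_{n-1}}$. For the remaining assertions, we may assume that $k=\bar k$.

Define $\Delta:Z\times\G_m^4\to Y$ by sending $(z,a)$ to the point with $b=x(z)$, $z_j=z$, $u_{ij}=x_i(z)$ and $v_{ij}=0$. The two classes in (1) pull back to $(a_1)(a_2)\gamma$ and $(a_3)(a_4)\gamma$, which are nonzero over $k(Z)(a)$. By (L2), this proves (1).

Let $x'$ be a solution over an extension $k'/k_n$ of odd degree $m$, and put $\beta=\cores_{k'/k_n}(x_1',x_2')$. The index of $\beta$ divides $2^m$, and $\beta$ is unramified over $k$ by (\ref{unram}). Since $(a_i)(x_i')=(a_i)(b_i)$ and $m$ is odd,
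\begin{equation}\label{forced}
(a_1)(a_2)\beta=(a_1)(a_2)(b_1)(b_2).
\end{equation}
View $\beta$ as an $S_n$-invariant unramified class on $Y$. The fibre $Y_1$ of $Y$ over $a=(1,1,1,1)$ is the product of $Z^n$ and a split torus, so $\beta|_{Y_1}$ comes from a unique unramified class on $Z^n$. A smooth compactification of $Z$ is unirational, and so has $H^1(-,\Z/2)=0$. The K\"unneth formula and $S_n$-invariance now give
$$\beta|_{Y_1}=\sum_{i=1}^n\mathrm{pr}_i^*\gamma'$$
for an unramified class $\gamma'\in\Br(Z)[2]$.

The unramified class $\Delta^*\beta$ comes from $Z$. Restricting to $a=(1,1,1,1)$ shows that it equals $n\gamma'=\gamma'$. Pulling back (\ref{forced}) gives $(a_1)(a_2)\gamma'=(a_1)(a_2)\gamma$ over $k(Z)(a)$, hence $\gamma'=\gamma$. The index of a Brauer class does not increase under specialization, so $2^n\le2^m$. This proves (3).
\end{proof}

Let $t=(t_1,\dots,t_4)$ be further variables. Put $K_0=k(a,b,t)$, and $K_n=k_n(t)$ for odd $n$. Let $Q_1,\dots,Q_9$ be the quaternion algebras over $K_0$ consisting of the five algebras (\ref{five}) for $x=t$ and the four algebras $(a_i,b_it_i)$. A \emph{splitting field} will mean a field that splits all nine.

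\begin{thm}\label{nine}
Let $n$ be odd. Every finite splitting field over $K_n$ has degree divisible by 16. The least degree of a splitting field that is not divisible by 32 is $16n$.
\end{thm}

\begin{proof}
If $x$ is a solution over an extension $k'/k_n$ of degree $n$, then $k'(\sqrt{t_1x_1},\dots,\sqrt{t_4x_4})$ is a splitting field of degree $16n$. For the lower bounds, we may replace $K_n$ by $\cM=k_n((t_1))\cdots((t_4))$.

Let $\cM'/\cM$ be a finite splitting field, with residue field $k'$, value group $\Gamma'$ and ramification index $e$. Let $J$ be the set of $i$ such that $a_i$ is a square in $k'$. Then $2^{|J|}$ divides $[k':k_n]$. Let $U$ be the $\mathbb F_2$-space of monomials in $t$, modulo squares, whose value lies in $2\Gamma'$. Then $|U|$ divides $e$. For $i\notin J$, the splitting of $(a_i,b_it_i)$ gives $t_i\in U$. Hence 16 divides $[\cM':\cM]$.

Suppose that 32 does not. Then $U$ is spanned by the $t_i$ with $i\notin J$, and $k'$ has odd degree over $k_n(\sqrt{a_i}:i\in J)$.

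We claim that $J$ is empty. If not, using the permutations $(12)(34)$ and $(13)(24)$, we may assume that $1\in J$. Then $t_1\notin U$, so $(t_1,y)=0$ over $\cM'$ implies $y\equiv1$ or $y\equiv t_1$. Also $t_1t_j\notin U$ for $j\ne1$. The first two symbols in (\ref{five}) therefore give $t_3\equiv t_4\equiv1$, and the fifth gives $t_2\equiv1$. So $J=\{1\}$ and $(a_2,b_2)$ is split by $k'$, hence by $k_n(\sqrt{a_1})$. This gives $(a_1)(a_2)(b_2)=0$ over $k_n$, contradicting (\ref{residue})(1).

Thus $[k':k_n]$ is odd, 16 divides $e$, and $t_i\equiv x_i$ for some $x_i\in k'^*$. The tuple $x$ is a solution over $k'$, so $[k':k_n]\ge n$.
\end{proof}

\begin{thm}\label{split}
The conclusion of Theorem \ref{B} holds for $PGL_2^9$, for a torus of rank 9 over $K_0$, and for the split groups $SO_r$ and $Spin_r$ with $r\ge360$.
\end{thm}

\begin{proof}
For $PGL_2^9$, this is (\ref{nine}). Writing $Q_j=(d_j,d_j')$, the equations $u_j^2-d_jv_j^2=d_j'$ define a torsor under a torus of rank 9, which is trivial exactly over the splitting fields.

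Let $q_j$ be the norm form of $Q_j$. Take 90 variables $s_{jl}$ and put $q=\perp_{j=1}^9\perp_{l=1}^{10}s_{jl}q_j$ over $K_n(s)$. This form lies in $I^3$ and has dimension 360. After adding a split form, it defines an $SO_r$-torsor which lifts to $Spin_r$. The spinor norm of a split form is surjective, so both torsors are trivial exactly when $q$ is hyperbolic. This happens over an extension of degree $16n$.

Suppose $q$ is hyperbolic over a finite extension of the Laurent field in the $s_{jl}$ over $K_n$, with ramification index not divisible by 32. As in the last proof, the values of the $s_{jl}$ satisfy at most four independent relations modulo 2. So at most eight variables share their value modulo 2 with another variable. Each $q_j$ is then a residue form of $q$, and is hyperbolic over the residue field. Hence the residue field is a splitting field, and (\ref{nine}) applies.
\end{proof}

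\section{An Example of Type $D_4$}

For a semisimple group $G$ with centre $Z$, let $\delta_G:G^{\ad}(M)\to H^1(M,Z)$ be the connecting homomorphism. In this section, we show that its image need not be stable under corestriction. We begin with a computation on a torus.

Let $F=\C(p,q,d)$ be a rational function field. The Galois group of $F(\sqrt[4]p,\sqrt q,\sqrt d)/F$ has generators $u,c,s$ which multiply these three radicals by $\sqrt{-1},-1,-1$ respectively, each fixing the other two. Consider the cyclic quartic extensions
$$E_1=F(\sqrt[4]p),\quad E_2=F(\sqrt[4]p\sqrt q),\quad E_1'=F(\sqrt[4]p\sqrt d),\quad E_2'=F(\sqrt[4]p\sqrt{q}\sqrt d).$$
Let $S$ be the torus $N_{E_1'/F}(x)N_{E_2'/F}(y)=N_{F(\sqrt d)/F}(v)$. Geometrically, it has coordinates $x_i,y_i$ ($i\in\Z/4$) and $v_0,v_1$, with the relation $\prod x_i\prod y_i=v_0v_1$. The element $u$ adds 1 to the indices of $x$ and $y$. The element $c$ adds 2 to those of $y$. The element $s$ adds 2 to those of $x$ and $y$ and exchanges $v_0,v_1$. Put $F_1=F(S)$ and $z=v_0v_1\in F_1^*$.

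\begin{lem}\label{norms}
The element $z$ is not the product of a square, a norm from $E_1(S)$, and a norm from $E_2(S)$.
\end{lem}

\begin{proof}
Put $E=E_1E_2$. For $F\subset M\subset E$, the group $\Pic(S_M)=H^1(M,\hat S)$ is dual to the Galois group of $ME_1'\cap ME_2'\cap M(\sqrt d)$ over $M$. It is zero for $M=F$, $F(\sqrt p)$, $E_1$, $E_2$, and it has order 2 for $M=E$.

Up to constants, the units on $S_{E_j}$ are generated by $x_0x_2$, $x_1x_3$, $y_0y_2$, $y_1y_3$, $v_0v_1$. These are defined over $F(\sqrt p)$, so their norms to $F_1$ are squares. Hence there are homomorphisms
$$\phi_j:\mathrm{Div}(S_{E_j})\to F_1^*/F^*F_1^{*2},\qquad \mathrm{div}(f)\mapsto N_{E_j/F}(f).$$
Let $\Pi$ be a prime divisor of $S_{E_j}$ over a prime divisor $\pi$ of $S$. If $\pi$ does not split completely, then $\Pi$ comes from $S_{F(\sqrt p)}$, where it is principal, so $\phi_j(\Pi)=1$. If $\pi$ splits completely, then $\phi_j(\Pi)$ depends only on $\pi$, and has odd order along $\pi$ and no other divisor.

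Suppose that the lemma is false. Since $z$ is a unit, its class is a product of terms $\phi_1(\Pi_1)\phi_2(\Pi_2)$, where $\Pi_1,\Pi_2$ lie over the same $\pi$ and $\pi$ splits completely in $S_E$. So it is in the image of the homomorphism
$$\Phi(D)=\phi_1(N_{E/E_1}D)\,\phi_2(N_{E/E_2}D),\qquad D\in\mathrm{Div}(S_E).$$
We show that $\Phi$ is trivial. It sends $\mathrm{div}(f)$ to $N_{E/F}(f)^2$, so it factors through $\Pic(S_E)$.

Put $X_i=x_ix_{i+1}$, $Y_i=y_iy_{i+1}$ and $w=X_0Y_0/v_0$. As a formal monomial, $w\cdot s(w)$ is the defining relation of $S$. So $s(w)=w^{-1}$ on $S$, and $w$ represents the nonzero class in $H^1(\langle s\rangle,\hat S)$. Thus $D=\mathrm{div}(1+w)$ is defined over $E$ and generates $\Pic(S_E)$. Its norms $D+cD$ and $D+u^2cD$ are the divisors of
\begin{align*}
f_1&=\frac{(v_0+X_0Y_0)(v_0+X_0Y_2)}{v_0X_0}=\frac{v_0}{X_0}+\frac{v_1}{X_2}+Y_0+Y_2\ \in E_1(S),\\
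f_2&=\frac{(v_0+X_0Y_0)(v_0+X_2Y_0)}{v_0Y_0}=\frac{v_0}{Y_0}+\frac{v_1}{Y_2}+X_0+X_2\ \in E_2(S).
\end{align*}
The norms of $f_1$ and $f_2$ are the products of their conjugates under $\langle u\rangle$. Both have numerator $\prod(v_0+X_iY_j)$, taken over $i-j$ even. So their quotient is the square $(\prod y_i/\prod x_i)^2$, and $\Phi(D)=1$.

It follows that $z\in F^*F_1^{*2}$. This is a contradiction, because the character $v_0v_1$ is not divisible by 2 in $\hat S$.
\end{proof}

Let $\Lambda_0=\{x\in\Z^4:\sum x_i\text{ even}\}$ and $\Lambda=\Z^4+\Z(\frac12,\frac12,\frac12,\frac12)$ be the coroot and coweight lattices of type $D_4$. Let $s$ act trivially on them, and let $u,c$ act by the commuting Weyl group elements
$$u(x_1,x_2,x_3,x_4)=(-x_2,x_1,-x_4,x_3),\qquad c(x_1,x_2,x_3,x_4)=(x_1,x_2,-x_3,-x_4).$$
Let $T$ and $T^{\ad}$ be the tori over $F_1$ with cocharacter lattices $\Lambda_0$ and $\Lambda$. We have $u^2=-1$ and $(1-u)\Lambda=\Lambda_0$. So $1-u$ gives an isomorphism $T^{\ad}\simeq T$, under which the natural isogeny $T\to T^{\ad}$ becomes the endomorphism $\varpi=1-u$ of $T$. Its kernel is $Z\simeq\mu_2^2$, and $u\varpi^2=2$. We write these tori additively.

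\begin{lem}\label{eta}
There is a class $\eta\in H^1(F_1,T)$ such that $2\eta$ has order 2 and $\varpi\eta$ is split by $F_1(\sqrt d)$.
\end{lem}

\begin{proof}
Let $T/\mu_2$ be the torus with cocharacter lattice $\Z^4$. The Galois orbits $\{\pm e_1,\pm e_2\}$ and $\{\pm e_3,\pm e_4\}$ give a surjection $R_{E_1/F}\G_m\times R_{E_2/F}\G_m\to T/\mu_2$ with quasi-trivial kernel. It is therefore surjective on $F_1$-points. The pullback of the double cover $T\to T/\mu_2$ is obtained by extracting a square root of the product of the two norms. Hence the kernel of $H^1(F_1,\mu_2)\to H^1(F_1,T)$ consists of the products of norms from $E_1(S)$ and $E_2(S)$.

Let $\zeta\in H^1(F_1,Z)$ be the image of $(z)$. By (\ref{norms}), its image in $H^1(F_1,T)$ has order 2. Let $T'$ be the twist of $T$ in which $s$ acts by $-1$. The same computation, with $E_j'$ in place of $E_j$, shows that $\zeta$ dies in $H^1(F_1,T')$. Since $\varpi^2$ is an isogeny, there is a coboundary $\xi$ for $T'$ with $\varpi^2\xi=\zeta$ as cocycles.

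Regard $\xi$ as a cochain for $T$. Let $\chi$ be the character of $F_1(\sqrt d)$, with values $0$ and $1$. Then
$$\xi_g+g\xi_h-\xi_{gh}=\chi(g)\cdot2g\xi_h=\chi(g)\zeta_h .$$
This represents $(d)\cup\zeta\in H^2(F_1,Z)$, which vanishes because $z$ is a norm from $F_1(\sqrt d)$. So we may alter $\xi$ by a cochain with values in $Z$ to get a cocycle $\eta$ for $T$. Then $2\eta=\zeta$, and $\varpi\eta=\varpi\xi$ is a coboundary over $F_1(\sqrt d)$.
\end{proof}

\begin{thm}\label{D4}
There exist a field $k$ finitely generated over $\C$, a simply connected group $G_0$ of type $D_4$ over $k$ with centre $\mu_2^2$, a quadratic extension $\ell/k$, and $g\in G_0^{\ad}(\ell)$ such that
$$\cores_{\ell/k}\delta_{G_0}(g)\notin\delta_{G_0}(G_0^{\ad}(k'))$$
for every extension $k'/k$ of odd degree.
\end{thm}

\begin{proof}
Every Galois action through the Weyl group is realized by a maximal torus of the split group \cite{gille,ragh}. So $T$ is a maximal torus of the split group $Spin_8$ over $F_1$. For $w\in\{u,\pm1\}$, the component $N_w$ of its normalizer over $w$ is a $T$-torsor. Twisting the group by a cocycle in $T^{\ad}$ changes the class $[N_u]$ by the image of that cocycle under $1-u:T^{\ad}\simeq T$. We therefore obtain an inner form $G_1\supset T$ with $[N_u]=\eta$. Squaring a point of $N_u$ shows that $[N_{-1}]=(1+u)\eta$.

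The images $N_u^{\ad}$ and $N_{-1}^{\ad}$ in $G_1^{\ad}$ have classes $\varpi\eta$ and $\varpi(1+u)\eta=2\eta$. By (\ref{eta}), $N_u^{\ad}$ has a point $g$ over $F_1(\sqrt d)$, and $N_{-1}^{\ad}$ has no point of odd degree. The class $\delta_{G_1}(g)$ is that of the fibre of $N_u$ over $g$, so it maps to $\eta$ in $H^1(F_1(\sqrt d),T)$. Its corestriction $\kappa\in H^1(F_1,Z)$ thus maps to $2\eta$.

The vectors $\lambda_1=(\frac12,0,\frac12,0)$ and $\lambda_2=(0,0,\frac12,\frac12)$ are fixed by $u$ and $c$ modulo $\Lambda$. They define points $\omega_1,\omega_2\in T^{\ad}(F_1)$ of order 2 which commute with $g$. No root is trivial on both, so their common centralizer has identity component $T^{\ad}$.

Let $k=F_1(r_1,r_2)$ with $r_1,r_2$ variables, and let $\ell=k(\sqrt d)$. Let $G_0$ be the twist of $G_1$ in which the automorphism $\sqrt{r_i}\mapsto-\sqrt{r_i}$ of $k(\sqrt{r_1},\sqrt{r_2})$ acts through conjugation by $\omega_i$. Let $h_0$ be a point of $G_1^{\ad}$ over a finite extension of $F_1$ which commutes with $\omega_1,\omega_2$, and let $w$ be its image in the Weyl group. Then $h_0$ is also a point of $G_0^{\ad}$. Identifying $Z$ with $\Lambda/\Lambda_0$, the commutator of lifts of $\omega_i$ and $h_0$ is $(1-w)\lambda_i$. Hence
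\begin{equation}\label{delta}
\delta_{G_0}(h_0)=\delta_{G_1}(h_0)+(r_1)\otimes(1-w)\lambda_1+(r_2)\otimes(1-w)\lambda_2 .
\end{equation}
In particular, $\cores_{\ell/k}\delta_{G_0}(g)=\kappa$.

If the theorem fails for these data, then $\kappa=\delta_{G_0}(h)$ with $h\in G_0^{\ad}(\cM)$, for some extension $\cM$ of $F_1((r_1))((r_2))$ of odd degree. Let $F'$ be its residue field and $v$ its valuation. We first show that $h$ may be taken constant.

Decompose $\mathfrak g=\Lie(G_1)_{F'}$ into eigenspaces $\mathfrak g_{ij}$ for $\omega_1,\omega_2$, where $i,j\in\{0,1\}$ and $\mathfrak g_{00}=\Lie(T)$. No $\mathfrak g_{ij}$ contains a nonzero nilpotent element. Otherwise the graded Jacobson--Morozov theorem would give an $\mathfrak{sl}_2$-triple with semisimple element in $\mathfrak g_{00}$, and hence a nonzero Galois-invariant vector in $\Lambda$. This is impossible, since $-1$ is in the image of the Galois group of $F'$. Now
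$$\Lie(G_0)_{\cM}=\bigoplus_{i,j}\mathfrak g_{ij}\otimes\cM\sqrt{r_1^ir_2^j},$$
and the four summands have values in distinct cosets of $v(\cM^*)$. So the leading term of a nonzero element $x$ lies in a single $\mathfrak g_{ij}$ and is not nilpotent. It follows that $v(x)$ is the least value of an eigenvalue of $\ad(x)$. Therefore $h$ preserves $v$ on $\Lie(G_0)_\cM$.

In a homogeneous basis of $\mathfrak g$, the matrices of $h^{\pm1}$ are thus integral over $\cM(\sqrt{r_1},\sqrt{r_2})$. The reduction $h_0\in G_1^{\ad}(F')$ commutes with $\omega_1,\omega_2$. By Hensel's lemma, $hh_0^{-1}$ has a unique lift to $G_1$ reducing to 1. By uniqueness, this lift lies in $G_0(\cM)$. Hence $\kappa=\delta_{G_0}(h_0)$.

By (\ref{delta}), we get $\kappa=\delta_{G_1}(h_0)$ and $(1-w)\lambda_i\in\Lambda_0$ for $i=1,2$. The signed permutation $w$ then preserves $\{1,3\}$ and $\{3,4\}$, so it is diagonal. It changes an even number of signs in each of $\{1,3\}$, $\{3,4\}$ and $\{1,2,3,4\}$, so $w=\pm1$. Since $N_{-1}^{\ad}(F')=\emptyset$, we have $w=1$. But then $\kappa$ dies in $H^1(F',T)$, whereas it maps to $2\eta\ne0$.
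\end{proof}

\section{Examples of Index 1}

In this section, we prove Theorem \ref{A}. We construct a torsor $X$ and adjoin a generic point of degree $17n$ to it. We then show that any point of odd degree $m$ produces a splitting field over $K_n$ whose degree is at most $512m$ and is not divisible by 32.

Fix $k,G_0,\ell,g$ as in (\ref{D4}). For $M\supset k$, let $I(M)\subset(M^*/M^{*2})^2$ be the image of $\delta_{G_0}$. It is the set of classes whose associated $G_0$-torsor is trivial. Carry out Section 3 over this field $k$, and put $Q_{j+9}=Q_j$ for $1\le j\le 9$. For $M\supset K_0$, let $M^\sharp$ be obtained by adjoining 54 variables $\rho_j,\sigma_j,\tau_j$ ($1\le j\le18$). From now on $F=K_0^\sharp$, and cohomology has coefficients $\Z/32$.

For $M\supset K_0$, let $C_N(M)\subset H^*(M)$ be the ideal generated by the corestrictions from splitting fields of degree at most $N$ over $M$. Put $C(M)=\bigcup_NC_N(M)$. These ideals are stable under restriction, and a corestriction of degree $m$ maps $C_N$ into $C_{mN}$.

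\begin{lem}\label{coeff}
If $\cM$ is a Laurent field over $M\supset K_0$, then all coefficients of a class in $C_N(\cM)$ lie in $C_N(M)$.
\end{lem}

\begin{proof}
We may assume $\cM=M((\pi))$. The two coefficients of $\theta$ are the residues of $\theta$ and $(\pi)\theta$. Residues commute with corestriction, and the residue field of a splitting field is a splitting field of no larger degree.
\end{proof}

For $1\le j\le18$, let $H_j$ be the connected $F$-group of tuples $(g_1,g_2,g_3,g_4)$ of units in the symbol algebras $(\rho_j,\sigma_j)_{32}$, $(\rho_j,\tau_j)_{32}$, $(\rho_j,\sigma_j\tau_j)_{32}$ of degree 32 and in $Q_j$, respectively, such that
\begin{equation}\label{H}
\Nrd(g_1)\Nrd(g_2)=\Nrd(g_3),\qquad \Nrd(g_2)=\Nrd(g_4).
\end{equation}
Let $f_j$ be the character $\Nrd(g_2)$ of $H_j$. Let $H_0=(G_0\times\G_m^2)/\mu_2^2$, with the characters $f_{19},f_{20}$ given by the squares of the coordinates of $\G_m^2$. The image of $H_0(M)$ under $(f_{19},f_{20})$ is the inverse image of $I(M)$ in $(M^*)^2$. Put $H=\prod_{j=0}^{18}H_j$ and $f_0=1$. For $M\supset F$ and a tuple $y=(y_j)$ in $M^*$, put
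$$\eps(y)=\prod_{j=1}^{18}(\rho_j)(\sigma_j)(y_j)\in H^{54}(M).$$
For $h\in H(M)$, write $\eps(h)=\eps(f_1(h),\dots,f_{18}(h))$.

\begin{lem}\label{eps}
Let $M\supset F$.
\begin{enumerate}
\item Suppose each $y_j$ is a reduced norm of $Q_j$ over $M$. Then $\eps(y)\in C_{512}(M)$. If moreover $y_j'\equiv y_j$ for all $j$, then $\eps(y')-\eps(y)\in2C(M)$.
\item Let $\cM$ be a Laurent field over $M$ and $h\in H(\cM)$. Then $\eps(h)=\eps(\bar y)$, where $\bar y_j\in M^*$ is the leading coefficient of $f_j(h)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Each $y_j$ is a norm from a quadratic \'etale algebra splitting $Q_j$. By the projection formula, $\eps(y)$ is a corestriction from the tensor product of nine of these algebras. This uses only one of the two indices $j$, $j+9$ for each $j\le 9$.

Write $y_j'=y_jw_j^2$ and expand $\eps(y')$. Every term other than $\eps(y)$ has a factor $(w_i^2)=2(w_i)$ for some $i$. Its other entries, $y_j$ or $w_j^2$, are reduced norms. So it lies in $2C(M)$.

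(2) Fix $j$ and drop it from the notation. Put $y=\Nrd(g_2)$ and $y'=\Nrd(g_1)$. The cup product of an algebra with one of its reduced norms is zero, so (\ref{H}) gives
$$(\rho)(\sigma)(y')=0,\qquad(\rho)(\tau)(y)=0,\qquad(\rho)(\sigma)(y)=-(\rho)(\tau)(y').$$
Let $i,i'$ be the exponents of one of the variables of $\cM$ in the leading terms of $y,y'$. Then
$$i'(\rho)(\sigma)=0,\qquad i(\rho)(\tau)=0,\qquad i(\rho)(\sigma)=-i'(\rho)(\tau).$$
One of $i,i'$ is a multiple of the other in $\Z/32$, so $i(\rho)(\sigma)=0$. Hence $(\rho)(\sigma)(y)=(\rho)(\sigma)(\bar y)$.
\end{proof}

We now define the torsor. Let $\cB$ be the open subset of an affine space over $F$ parametrizing

\indent $\bullet$ a monic separable polynomial of degree 17, with associated \'etale algebra $E$,\\
\indent $\bullet$ units $\alpha_0,\dots,\alpha_{20}$ of $E$, and\\
\indent $\bullet$ nonzero scalars $\lambda_0,\dots,\lambda_{20},c,c'$.

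\noindent Put $\alpha_{21}=(\alpha_0\cdots\alpha_{20})^{-1}$. Let $\cX\to\cB$ parametrize an element $h\in H$, units $u_j$ of the quaternion algebras $(c,\alpha_j)$ over $E$ for $0\le j\le21$, and units $z_j$ of the quaternion algebra $(c,c')$ for $0\le j\le 20$, such that
\begin{equation}\label{X}
\prod_{j=0}^{21}\Nrd(u_j)=1,\qquad N_E(\Nrd(u_j))=\lambda_jf_j(h)\Nrd(z_j)\quad(0\le j\le20).
\end{equation}
The morphism $\cX\to\cB$ is smooth with geometrically integral fibres. Put $K=F(\cB)$.

\begin{lem}\label{torsor}
There are a connected semisimple group $G$ over $K$ and a $G$-torsor $X$ such that, for every $M\supset K$, we have $X(M)\ne\emptyset$ if and only if $\cX_K(M)\neq\emptyset$.
\end{lem}

\begin{proof}
Let $\tilde G$ be the product of $G_0$ and one group $SL_1$ for each algebra variable in (\ref{H}) and (\ref{X}), with Weil restriction from $E$ for the $u_j$. Let $\tilde Z$ be its centre. The image of $\delta_{\tilde G}$ in $H^1(M,\tilde Z)$ is the product of $I(M)$ and the groups of reduced norms, taken modulo squares or 32nd powers.

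Read the first equation of (\ref{H}) modulo 32nd powers, and the other equations of (\ref{H}) and (\ref{X}) modulo squares. They take the form $\phi_*(y)=\lambda$, where $y$ is in the image of $\delta_{\tilde G}$, the map
$$\phi:\tilde Z\to Z'=\mu_{32}^{18}\times\mu_2^{18}\times R_{E/K}\mu_2\times\mu_2^{21}$$
is a homomorphism, and $\lambda\in H^1(K,Z')$ is given by the $\lambda_j$. Each equation has a variable occurring in no other, namely $g_3$, $g_4$, $u_{21}$ or $z_j$. So $\phi$ is surjective. Moreover, rescaling these variables turns a solution modulo powers into an exact solution.

Let $G=\tilde G/\ker\phi$, and let $X$ be given by the image of $\lambda$ in $H^1(K,G)$. Then $X(M)\neq\emptyset$ if and only if $\lambda$ lies in the image of $\delta_G=\phi_*\delta_{\tilde G}$ over $M$.
\end{proof}

Fix an odd $n$. Let $\cY$ be the variety parametrizing a point $b\in\cB$, a monic separable polynomial of degree $17n$ with associated algebra $A$, and a point of $\cX_b(A)$. It is smooth and geometrically integral over $F$. Put $K'=F(\cY)\supset K$. Then $X$ has a point over an extension of $K'$ of degree $17n$. It also has a point over $K'(\sqrt c)$, where the algebras containing the $u_j$ and $z_j$ are split. So $X_{K'}$ has a zero-cycle of degree 1.

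Suppose that $X$ has a point over an extension $L/K'$ of odd degree $m$. Choose a point of $\cX_K(L)$, let $h_L\in H(L)$ be its first component, and put
$$\theta=\cores_{L/K'}\eps(h_L)\in C_{512m}(K').$$
By (\ref{eps})(2), applied to the completions of $L$, the class $\theta$ is unramified over $F$. By (L3) and (\ref{coeff}), its value at any point of $\cY(M)$ lies in $C_{512m}(M)$.

\begin{lem}\label{value}
Let $A$ be an \'etale algebra of degree $17n$ over $M\supset F$, and let $h\in H(A)$. There are points of $\cY(M)$ with $c=1$, algebra $A$ and first component $h$. The class $\theta$ has the same value $\theta(A,h)$ at all of them. This value does not change when $h$ moves along a rational curve.
\end{lem}

\begin{proof}
For $c=1$, the algebras $(c,\alpha_j)$ and $(c,c')$ are matrix algebras, by isomorphisms depending regularly on the parameters. The equations (\ref{X}) merely prescribe the determinants of $u_{21}$ and the $z_j$. So the points in question are given by arbitrary choices of $b$ with $c=1$, of a generator of $A$, and of an element of
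$$(GL_2^{21}\times SL_2)(A\otimes E)\times SL_2^{21}(A).$$
We can move the last element to the identity along rational curves, and then move $b$ and the generator along a line. The parametrization is also regular in $h$. Now apply (L3).
\end{proof}

The next proposition is the step which uses Section 4.

\begin{prop}\label{key}
Let $E$ be an \'etale algebra of degree 17 over $M\supset F$, and let $h\in H(E)$, viewed diagonally in $H(E^n)$. Then
$$\theta(E^n,h)-\cores_{E/M}\eps(h)\in2C(M).$$
\end{prop}

\begin{proof}
Let $W$ be the variety of pairs consisting of a monic separable polynomial of degree 17 and a point of $H$ over its algebra. By (L2), (L3) and (\ref{coeff}), it suffices to treat the generic pair, over $M=F(W)$. Then $E/M$ is a field extension whose Galois closure has group $S_{17}$. Put $\xi_j=f_j(h)\in E^*$.

For a set $\Sigma$ of $M$-embeddings of $E$ in $\bar M$, let $M_\Sigma$ be the fixed field of the stabilizer of $\Sigma$. Put $\xi_{\Sigma,j}=\prod_{\iota\in\Sigma}\iota(\xi_j)\in M_\Sigma^*$. The norm of a reduced norm is a reduced norm, so (\ref{eps})(1) applies to the tuple $\xi_\Sigma$. We claim that
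\begin{equation}\label{even}
\text{if }|\Sigma|\ge2,\ M'/M_\Sigma\text{ is finite and }(\xi_{\Sigma,19},\xi_{\Sigma,20})\in I(M'),\text{ then }[M':M_\Sigma]\text{ is even.}
\end{equation}
Indeed, $M_\Sigma$ is the function field of the smooth variety of points of $W$ together with a monic factor of degree $|\Sigma|$ of the polynomial. This variety has an $F$-point at which the factor defines the algebra $\ell F\times F^{|\Sigma|-2}$, and at which $h$ is a lift of $g$ to $H_0$ on $\ell F$ and is trivial elsewhere. At that point, $(\xi_{\Sigma,19},\xi_{\Sigma,20})$ has class $\cores_{\ell/k}\delta_{G_0}(g)$. By (\ref{D4}), the $G_0$-torsor of this class has no point of odd degree over $k$. Since $F/k$ is purely transcendental, (\ref{even}) follows from (L2) and (L4).

Next we construct a point $P$ of $\cY$ over the rational function field $M(\lambda_0,\dots,\lambda_{20},c,c')$. Let $b$ be given by $E$, by these variables, and by $\alpha_j=\lambda_j\xi_j$. The fibre $\cX_b$ has a point over $E(\lambda,c,c')$ with first component $h$. To obtain it, write $E\otimes_ME=E\times E'$. Take $z_j=1$, and take $u_j$ to have reduced norm $\alpha_j$ on the first factor and to equal 1 on the second. On the first factor we use $\sqrt{-1}$ times the standard generator with square $\alpha_j$. Let $P$ be given by $n$ copies of this point. It is regular at $c=1$, so $\theta(P)=\theta(E^n,h)$ by (L3).

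Completing at $P$, we embed $K'$ in a Laurent field $\cM$ over $M$ whose variables include $\lambda_0,\dots,\lambda_{20},c,c'$. Over $\cM$, we have $\theta=\theta(E^n,h)$. The algebra attached to the generic point of $\cB$ becomes $E\otimes_M\cM$, and its other parameters agree with those of $b$ up to squares.

Write $L\otimes_{K'}\cM$ as a product of fields. Let $\cM'$ be a factor, with residue field $M'$ and ramification index $e$. Let $h'\in H(\cM')$ be the image of $h_L$, and let $\bar y_j$ be the leading coefficient of $f_j(h')$. By (\ref{eps}) and (\ref{coeff}), we have $\eps(\bar y)\in C(M')$, and $\cM'$ contributes
$$e\cdot\cores_{M'/M}\eps(\bar y)$$
to $\theta(E^n,h)$. We show that, modulo $2C(M)$, this contribution is $\cores_{E/M}\eps(h)$ if $[\cM':\cM]$ is odd, and zero otherwise. Since $m$ is odd, the proposition will follow. The assertion is clear for even $e$, so assume that $e$ is odd.

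Write $E\otimes_MM'=\prod E_i$. The values of $c$ and $\alpha_j$ are independent modulo 2. So a reduced norm of $(c,\alpha_j)$ over $E_i\otimes_{M'}\cM'$ is one of $1,c,\alpha_j,c\alpha_j$ up to a square. Likewise, a reduced norm of $(c,c')$ is one of $1,c,c',cc'$ up to a square. We now read (\ref{X}) modulo squares, $c$ and $c'$.

The $i$th component of $\Nrd(u_j)$ is $\alpha_j^{v_{ij}}$ with $v_{ij}\in\{0,1\}$. Comparing exponents of $\lambda_j$ in the first equation gives $v_{ij}=v_{i,21}$ for all $j$. Let $\Sigma$ be the set of embeddings of $E$ belonging to the factors $E_i$ with $v_{i,21}=1$. Then $M_\Sigma\subset M'$, and the remaining equations become
$$\lambda_j^{|\Sigma|}\xi_{\Sigma,j}=\lambda_jf_j(h').$$
The case $j=0$ shows that $|\Sigma|$ is odd. Hence $f_j(h')=\xi_{\Sigma,j}$ modulo squares, $c$ and $c'$, for all $j$. In particular, $\bar y_j\equiv\xi_{\Sigma,j}$ in $M'$. By (\ref{eps})(1), the contribution of $\cM'$ modulo $2C(M)$ is
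$$[M':M_\Sigma]\cdot\cores_{M_\Sigma/M}\eps(\xi_\Sigma),\qquad\text{where }\eps(\xi_\Sigma)\in C(M_\Sigma).$$

If $|\Sigma|=1$, then $M_\Sigma\simeq E$, $\eps(\xi_\Sigma)=\eps(h)$ and $[\cM':\cM]=17e[M':M_\Sigma]$, so the assertion holds.

Suppose $|\Sigma|\ge3$. The pair $(\xi_{\Sigma,19},\xi_{\Sigma,20})$ lies in $I(\cM'(\sqrt c,\sqrt{c'}))$. This field is a Laurent field over $M'$, so the pair lies in $I(M')$ by (L4). By (\ref{even}), the degree $[M':M_\Sigma]$ is even. Thus $[\cM':\cM]$ is even and the contribution lies in $2C(M)$.
\end{proof}

\begin{thm}\label{main}
Let $G$ and $X$ be as in (\ref{torsor}). For every odd $n$, there is a finitely generated extension $K'/K$ such that $X$ becomes trivial over extensions of $K'$ of degrees 2 and $17n$, and every closed point of $X_{K'}$ of odd degree has degree at least $n/32$.
\end{thm}

\begin{proof}
With the notation above, we must show that $m\ge n/32$. For $M\supset K_0$, let $\partial:H^{54}(M^\sharp)\to\Z/32$ be the coefficient of $\prod_j(\rho_j)(\sigma_j)(\tau_j)$ over the Laurent field in these variables. It is unchanged under extension of $M$. By (\ref{coeff}), $\partial C_N(M^\sharp)$ lies in the subgroup generated by the degrees of the splitting fields of degree at most $N$ over $M$.

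If $M$ is a splitting field, define $h^*\in H(M^\sharp)$ as follows. Its component in $H_0$ is trivial. In $H_j$, take $g_1,g_2,g_3$ to be fixed elements defined over $F$ with reduced norms $\sigma_j,\tau_j,\sigma_j\tau_j$, and take any $g_4$ of reduced norm $\tau_j$. Then $\eps(h^*)=\prod_j(\rho_j)(\sigma_j)(\tau_j)$.

By (\ref{nine}), there is a splitting field $L_1/K_1$ of degree 16. Put $E=K_1^\sharp\times L_1^\sharp$ and $h=(1,h^*)$. Then $\partial\cores_{E/K_1^\sharp}\eps(h)=16$. Every finite splitting field over $K_1$ has degree divisible by 16, so $\partial$ vanishes on $2C(K_1^\sharp)$. By (\ref{key}),
$$\partial\theta(E^n,h)=16 .$$

Again by (\ref{nine}), there is a splitting field $L_n/K_n$ of degree $16n$. Put $A=(K_n^\sharp)^n\times L_n^\sharp$ and $h'=(1,\dots,1,h^*)$. Embed $K_1$ and $K_n$ over $K_0$ in an algebraically closed field $\Omega$. Over $\Omega^\sharp$, each of the pairs $(E^n,h)$ and $(A,h')$ becomes a split algebra with $n$ components equal to 1 and $16n$ components of the form $h^*$. They differ only in the choice of the matrices $g_4$ of determinant $\tau_j$, and any two such choices are joined by rational curves. By (\ref{value}),
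$$\partial\theta(A,h')=\partial\theta(E^n,h)=16\ne0 .$$

But $\theta(A,h')\in C_{512m}(K_n^\sharp)$. Hence there is a splitting field over $K_n$ whose degree is at most $512m$ and is not divisible by 32. By (\ref{nine}), $16n\le512m$.
\end{proof}

Taking $n>32N$ gives Theorem \ref{A}.

\begin{rem}
Let $K^*$ be a nonprincipal ultraproduct of the fields $K'$ of (\ref{main}), as $n$ varies. The torsor $X$ has index 1 over every factor, but it has no closed point of odd degree over $K^*$. So having a zero-cycle of degree 1 is not a first-order property of torsors under $G$. In particular, there is no $K$-variety which has a point over exactly those extensions of $K$ over which $X$ has index 1.
\end{rem}

\begin{thebibliography}{SVdB92}

\bibitem[BM02]{BM} P. Barquero and A. Merkurjev, Norm principle for reductive algebraic groups, in \emph{Algebra, Arithmetic and Geometry (Mumbai, 2000)}, Tata Inst. Fund. Res., 2002.

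\bibitem[BL90]{BL} E. Bayer-Fluckiger and H. W. Lenstra, Jr., Forms in odd degree extensions and self-dual normal bases, \emph{Amer. J. Math.} 112 (1990).

\bibitem[Bha16]{bhaskhar} N. Bhaskhar, On Serre's injectivity question and norm principle, \emph{Comment. Math. Helv.} 91 (2016).

\bibitem[CT95]{CTbir} J.-L. Colliot-Th\'el\`ene, Birational invariants, purity and the Gersten conjecture, \emph{Proc. Sympos. Pure Math.} 58, Part 1 (1995).

\bibitem[CT14]{CTtori} J.-L. Colliot-Th\'el\`ene, Groupe de Brauer non ramifi\'e d'espaces homog\`enes de tores, \emph{J. Th\'eor. Nombres Bordeaux} 26 (2014).

\bibitem[CT20]{CTdP} J.-L. Colliot-Th\'el\`ene, Z\'ero-cycles sur les surfaces de del Pezzo (Variations sur un th\`eme de Daniel Coray), arXiv:2005.06876.

\bibitem[Flo06]{florence} M. Florence, Points rationnels sur les espaces homog\`enes et leurs compactifications, \emph{Transform. Groups} 11 (2006).

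\bibitem[Gil04]{gille} P. Gille, Type des tores maximaux des groupes semi-simples, \emph{J. Ramanujan Math. Soc.} 19 (2004).

\bibitem[GS17]{GS} R. Gordon-Sarney and V. Suresh, Totaro's question on zero-cycles on torsors, arXiv:1702.00516.

\bibitem[ORS26]{ORS} D. Ofek, Z. Reichstein and F. Scavia, Finite abelian subgroups of algebraic groups, arXiv:2608.01595.

\bibitem[Rag04]{ragh} M. S. Raghunathan, Tori in quasi-split groups, \emph{J. Ramanujan Math. Soc.} 19 (2004).

\bibitem[Sal84]{saltman} D. J. Saltman, Noether's problem over an algebraically closed field, \emph{Invent. Math.} 77 (1984).

\bibitem[San81]{sansuc} J.-J. Sansuc, Groupe de Brauer et arithm\'etique des groupes alg\'ebriques lin\'eaires sur un corps de nombres, \emph{J. Reine Angew. Math.} 327 (1981).

\bibitem[Sca26]{scavia} F. Scavia, The norm principle for extended Clifford groups, arXiv:2609.30607.

\bibitem[SVdB92]{SvdB} A. Schofield and M. Van den Bergh, The index of a Brauer class on a Brauer--Severi variety, \emph{Trans. Amer. Math. Soc.} 333 (1992).

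\bibitem[Ser95]{serre} J.-P. Serre, Cohomologie galoisienne: progr\`es et probl\`emes, \emph{Ast\'erisque} 227 (1995).

\bibitem[Tot04]{totaro} B. Totaro, Splitting fields for $E_8$-torsors, \emph{Duke Math. J.} 121 (2004).

\bibitem[Voi25]{voisin} C. Voisin, Unboundedness of zero-cycles on higher dimensional Fano manifolds, arXiv:2511.23080.

\end{thebibliography}

\end{document}
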